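\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem*{conjecture}{Conjecture}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\RG}{R\Gamma}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Sq}{Sq}

\begin{document}
\title[A symplectic M\"unzner theorem]{A symplectic M\"unzner theorem for Gauss images of hypersurfaces in spheres}
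\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that M\"unzner's restrictions on isoparametric hypersurfaces hold for every closed hypersurface of the sphere whose Gauss image is an embedded Lagrangian submanifold of the complex hyperquadric. In particular, the Gauss map has degree $1,2,3,4$ or $6$ over its image. The proof extends the contact Bott--Samelson theorem from points to hypersurfaces.
\end{abstract}

\maketitle

\section{Introduction}
\label{Sec:Intro}

Isoparametric hypersurfaces supply symplectic geometry with Lagrangian submanifolds. This paper goes in the opposite direction. We show that the basic topological restrictions on these hypersurfaces follow from a single symplectic property, with no assumption on the curvature.

Let $N^n\subset S^{n+1}$ be a closed isoparametric hypersurface with $g$ distinct principal curvatures. M\"unzner \cite{Mu} proved that $g\in\{1,2,3,4,6\}$, and that the $\Z_2$-homology of $N$ is determined by $g$ and two multiplicities $m_1,m_2$. Further restrictions on the multiplicities are due to Abresch \cite{Ab} and Stolz \cite{St}.

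The Gauss map $\mathcal{G}:N\to Q_n(\C)$ of any oriented hypersurface of the sphere is a Lagrangian immersion \cite{Pa}. For an isoparametric hypersurface it is a $g$-fold covering of an \emph{embedded} Lagrangian submanifold \cite{MO}. Iriyeh, Ma, Miyaoka and Ohnita \cite{IMMO} inserted M\"unzner's Betti numbers into Floer theory, and proved that most of these Gauss images are Hamiltonian non-displaceable. Embeddedness of the Gauss image is a flexible condition. The hypersurfaces that satisfy it depend on an arbitrary function, and need not be isoparametric or Dupin (Remark \ref{rem:examples}).

Our main theorem says that this condition has the same topological consequences.

\begin{theorem}\label{thm:main}
Let $N^n$, $n\ge2$, be a closed hypersurface embedded in $S^{n+1}$. Suppose that $L=\mathcal{G}(N)$ is an embedded $n$-dimensional submanifold of $Q_n(\C)$, and let $g$ be the degree of the covering $N\to L$. Then
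\[
g\in\{1,2,3,4,6\},
\]
and there are positive integers $m_1,m_2$ with $g(m_1+m_2)=2n$ such that
\begin{equation}\label{eq:betti}
\sum_i\dim H_i(N;\Z_2)\,t^i=\frac{(1+t^{m_1})(1+t^{m_2})(1-t^n)}{1-t^{m_1+m_2}} .
\end{equation}
These integers satisfy
\[
\begin{array}{ll}
m_1=m_2=n &\text{if } g=1,\\
m_1=m_2\in\{1,2,4,8\} &\text{if } g=3,\\
m_1+m_2 \text{ is odd, or } \min(m_1,m_2)=1, \text{ or } m_1=m_2=2 &\text{if } g=4,\\
m_1=m_2\in\{1,2\} &\text{if } g=6.
\end{array}
\]
The same conclusions hold for every embedded Lagrangian submanifold $L\subset Q_n(\C)$ that is covered, with degree $g$, by a Legendrian submanifold of $S^*S^{n+1}$ which is Legendrian isotopic to the Legendrian lift of $N$.
\end{theorem}

Formula \eqref{eq:betti} is M\"unzner's formula. For $g\neq4$ the triples $(g,m_1,m_2)$ allowed by the theorem are exactly those of isoparametric hypersurfaces, so the list is sharp. For $g=4$ we do not obtain Stolz's finer restriction.

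The geometric input is a theorem on arbitrary closed manifolds. Let a closed hypersurface $N$ divide a closed manifold $M$ into two compact domains $B_1,B_2$. Let $\Lambda_N\subset S^*M$ be the \emph{Legendrian lift} of $N$, which consists of the conormal directions pointing into $B_1$. A \emph{simple loop} at a Legendrian submanifold $\Lambda$ is a Legendrian isotopy $\{\Lambda_t\}_{0\le t\le T}$ such that
\begin{itemize}
\item $\Lambda_0=\Lambda_T=\Lambda$, and $\Lambda_t\cap\Lambda=\emptyset$ for $0<t<T$;
\item at $t=0$ and $t=T$ the isotopy is everywhere transverse to the contact distribution, with the same sign.
\end{itemize}

\begin{theorem}\label{thm:thom}
If there is a simple loop at $\Lambda_N$, then for $j=1,2$ the homotopy fibre of the inclusion $N\to B_j$ has the integral homology of a sphere $S^{m_j}$. Moreover, there are a local system $\cL_j$ on $B_j$ with fibre $\Z$ and a Thom class $U_j\in H^{m_j+1}(B_j,N;\cL_j)$. This means that
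\begin{equation}\label{eq:thom}
U_j\cup\ :\ H^i(B_j;\cE)\longrightarrow H^{i+m_j+1}(B_j,N;\cL_j\otimes\cE)
\end{equation}
is bijective for every local system $\cE$ of finitely generated abelian groups.
\end{theorem}

Conversely, a simple loop exists whenever $B_1$ and $B_2$ are disc bundles (Proposition \ref{prop:converse}). So a simple loop is a contact-invariant substitute for the decomposition of the sphere into tubes around two focal submanifolds.

We now describe the closest earlier work. Thorbergsson \cite{Th} extended M\"unzner's theorem to compact proper Dupin hypersurfaces by showing that both sides are disc bundles. Grove and Halperin \cite{GH} studied the homotopy theory of such decompositions; see \cite{Ce} for a recent survey. In our setting there are no focal submanifolds or curvature foliations to start from. When $N$ bounds a small ball, Theorem \ref{thm:thom} is a contact Bott--Samelson theorem of the kind proved by Frauenfelder, Labrousse and Schlenk \cite{FLS} and by Dahinden \cite{Da}; see Remark \ref{rem:BS}. The case $g=1$ of Theorem \ref{thm:main} is related to the theorem of Biran and Cornea \cite{BC} on Lagrangian submanifolds of even-dimensional quadrics with $H_1(L;\Z)=0$.

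Several ideas in the proofs come from elsewhere. Having a simple loop is essentially Sylvan's condition of being a swappable stop \cite{Sy}. Kuo and Li \cite{KL} related such loops to spherical adjunctions and Serre functors of sheaf categories, and Lemma \ref{lem:adjoint} is an instance of that picture. The passage from finiteness to a Thom class is a version of the characterization of Poincar\'e spaces by Spivak \cite{Sp} and Klein \cite{Kl}. The cohomological calculations of Section \ref{Sec:restrictions} are in the spirit of \cite{Mu}, \cite{Ab} and \cite{GH}. We give them in full, since we have only Thom classes in place of sphere bundles, and since the deck group of the Gauss map shortens them.

The plan is as follows. Section \ref{Sec:Gauss} produces a simple loop from an embedded Gauss image. Section \ref{Sec:sheaves} recalls our main tool, the sheaf quantization of Guillermou, Kashiwara and Schapira. Theorem \ref{thm:thom} is proved in Section \ref{Sec:Thom}. In Section \ref{Sec:topology} we identify $m_1+m_2$ with $2n/g$ and compute the homology of $N$. Section \ref{Sec:restrictions} completes the proof of Theorem \ref{thm:main}, and Section \ref{Sec:open} lists what remains open.

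All manifolds are smooth, and $M$, $N$, $L$ and all Legendrian submanifolds are closed and connected.

\section{Gauss images and simple loops}
\label{Sec:Gauss}

Identify $S^*S^{n+1}$ with the manifold of orthonormal pairs $(x,\nu)$ in $\R^{n+2}$. The Reeb flow of the contact form $\alpha=\langle\nu,dx\rangle$ is the geodesic flow $\phi_t$. It is a free action of $\R/2\pi\Z$, with quotient map
\[
\pi:S^*S^{n+1}\to Q_n(\C),\qquad \pi(x,\nu)=[x+\sqrt{-1}\,\nu],
\]
and $d\alpha$ is a constant multiple of the pull-back of the K\"ahler form. If $\nu$ is the unit normal of $N$ pointing into $B_1$, then $\Lambda_N=\{(x,\nu(x))\}$, and the Gauss map is the restriction of $\pi$ to $\Lambda_N\cong N$.

\begin{proposition}\label{prop:loop}
Let $\Lambda\subset S^*S^{n+1}$ be a Legendrian submanifold such that $L=\pi(\Lambda)$ is an embedded $n$-dimensional submanifold. Let $g$ be the degree of $\Lambda\to L$, and put $T=2\pi/g$. Then $\phi_T$ generates a free action of $\Z_g$ on $\Lambda$, and $\{\phi_t(\Lambda)\}_{0\le t\le T}$ is a simple loop.
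\end{proposition}

\begin{proof}
Since $L$ is Lagrangian, $\alpha$ restricts to a closed, nowhere vanishing $1$-form on $\pi^{-1}(L)$. The submanifold $\Lambda$ is a compact leaf of its kernel foliation. The flow permutes the leaves, so $\phi_t(\Lambda)$ is either equal to $\Lambda$ or disjoint from it. The flow is transverse to the leaves, so the stabilizer of $\Lambda$ in $\R/2\pi\Z$ is finite. This stabilizer acts simply transitively on each fibre of $\Lambda\to L$, and hence has order $g$.
\end{proof}

A Legendrian isotopy extends to a contact isotopy, which carries simple loops to simple loops. Under either hypothesis of Theorem \ref{thm:main} there is therefore a simple loop at $\Lambda_N$, and $\Z_g$ acts freely on $N$.

\begin{remark}\label{rem:examples}
A Hamiltonian isotopy of $Q_n(\C)$ lifts to a contact isotopy that commutes with $\phi_t$. So the second hypothesis of Theorem \ref{thm:main} is invariant under Hamiltonian isotopies of $L$. If the isotopy is $C^1$-small, it moves $\Lambda_N$ to the lift of another embedded hypersurface. Starting from an isoparametric hypersurface, every $C^2$-small function on its Gauss image thus gives a hypersurface satisfying the first hypothesis.
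\end{remark}

\begin{proposition}\label{prop:converse}
If $B_1$ and $B_2$ are the unit disc bundles of Euclidean vector bundles, then there is a simple loop at $\Lambda_N$.
\end{proposition}

\begin{proof}
Give each $B_j$ a connection metric with flat fibres. Its geodesics normal to $N$ are the diameters of the fibres. Moving along the diameters of $B_2$ gives a Legendrian isotopy from $\Lambda_N$ to the lift of $N$ with the opposite co-orientation. Moving on along the diameters of $B_1$ returns to $\Lambda_N$. We join the two isotopies smoothly by a reparametrization. Each intermediate Legendrian either lies over $M\setminus N$ or is the opposite lift of $N$, so it misses $\Lambda_N$. The two ends of the loop cross $N$ in the same direction.
\end{proof}

\section{Sheaf quantization of Legendrian isotopies}
\label{Sec:sheaves}

We use the microlocal theory of sheaves \cite{KS}, with coefficient ring $\bk=\Z$ or $\Z_2$. Tensor products and duals are derived.

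\subsection{Transport along an isotopy}

For a Legendrian submanifold $\Lambda\subset S^*M$, let $D_\Lambda\subset D^b(\bk_M)$ be the full subcategory of complexes whose microsupport, away from the zero section, lies over $\Lambda$. A Legendrian isotopy $\{\Lambda_t\}$ sweeps out a conic Lagrangian submanifold of $T^*(M\times[0,T])$, which we call its \emph{trace}.

\begin{theorem}[{\cite[Theorem 3.7 and Proposition 3.12]{GKS}}]\label{thm:GKS}
Every $F\in D_{\Lambda_0}$ extends, uniquely and functorially, to a complex on $M\times[0,T]$ whose microsupport away from the zero section lies in the trace. The restrictions $F\mapsto F_t$ are equivalences $D_{\Lambda_0}\to D_{\Lambda_t}$. For every contact isotopy $\{\psi_t\}$ there are kernels $K_t$ on $M\times M$ such that $K_t\circ$ is an autoequivalence of $D^b(\bk_M)$, and $F_t=K_t\circ F$ whenever $\Lambda_t=\psi_t(\Lambda_0)$.
\end{theorem}

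The uniqueness statement has three consequences.
\begin{enumerate}
\item[(T1)] Complexes with locally constant cohomology are unchanged. In particular, $\RG(M;F_t)$ does not depend on $t$.
\item[(T2)] If $\Lambda'$ is a Legendrian submanifold disjoint from $\Lambda_t$ for $a\le t\le b$, then $\Hom(G,F_a)\cong\Hom(G,F_b)$, naturally in $G\in D_{\Lambda'}$. Indeed, we can extend the isotopy by a contact isotopy that is the identity near $\Lambda'$, and the resulting autoequivalence fixes $G$.
\item[(T3)] If $\Lambda_t$ is the lift of $f_t(N)$ for an isotopy $f_t$ of $M$ with $f_0=\mathrm{id}$, then $F_t=(f_t)_*F$.
\end{enumerate}

\subsection{Sheaves along the lift of a hypersurface}

Write $B_j^\circ$ for the interior of $B_j$. The constant sheaf $\bk_{B_1}$ on the closed set $B_1$ belongs to $D_{\Lambda_N}$. So does the extension by zero of any complex on $B_2^\circ$ with locally constant cohomology.

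Any $X\in D_{\Lambda_N}$ has locally constant cohomology on $B_1$ and on $B_2^\circ$. We denote the two restrictions by $X^{(1)}$ and $X^{(2)}$, and extend $X^{(2)}$ to $B_2$ by direct image. There are exact triangles
\begin{gather}
\RG(B_2,N;X^{(2)})\to \RG(M;X)\to \RG(B_1;X^{(1)})\xrightarrow{+1},\label{eq:tri1}\\
\mu X\to X^{(1)}|_N\to X^{(2)}|_N\xrightarrow{+1},\label{eq:tri2}
\end{gather}
where the stalks of $\mu X=\RG_{B_1}(X)|_N$ are the microlocal stalks of $X$. We say that $X$ is \emph{simple of degree} $e$ if $\mu X$ is locally $\bk[-e]$. For example, $\bk_{B_1}$ is simple of degree $0$.

\begin{lemma}\label{lem:simple}
For every loop $\{\Lambda_t\}_{0\le t\le T}$ at $\Lambda_N$ there is an integer $s$ with the following property. If $X$ is simple of degree $e$, then $X_T$ is simple of degree $e+s$. If moreover the stalks of $X$ have finitely generated cohomology, then so do those of $X_T$.
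\end{lemma}

\begin{proof}
The trace is smooth and connected. Along it, the microlocal stalks of the extension of $X$ are constant up to shift, and the shift is a Maslov index that depends only on the trace \cite[\S7.5]{KS}. This proves the first assertion.

For the second, it suffices to consider one point $p$ in each $B_j^\circ$. Choose $p$ to be a regular value of the projection $\bigsqcup_t\Lambda_t\to M$. Near $\{p\}\times[0,T]$, the projection of the trace to $M\times[0,T]$ is then a finite union of graphs $t=\tau_i(x)$. After moving $p$ slightly, any two of these graphs are either disjoint or equal near $p$. As $t$ crosses $\tau_i(p)$, the stalk $(X_t)_p$ changes by at most two exact triangles, one for each co-orientation. Their third terms are microlocal stalks, hence shifts of $\bk$.
\end{proof}

\begin{lemma}\label{lem:sphere}
Let $M=S^{n+1}$ and $\bk=\Z_2$. Let $K_t$ be the kernels of the geodesic flow, run in the direction in which closed balls expand. For every $F$ there is a morphism $K_{2\pi}\circ F\to F[-2n]$ whose cone has locally constant cohomology.
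\end{lemma}

\begin{proof}
For $0\le t<\pi$, the kernel $K_t$ is the constant sheaf on $\{\operatorname{dist}(p,q)\le t\}$; see \cite[Example 3.11]{GKS}. So the stalk of $K_\pi=K_{\pi/2}\circ K_{\pi/2}$ at $(p,q)$ is the cohomology of the intersection of the closed hemispheres centred at $p$ and $q$. This intersection is contractible if $q\ne-p$, and is $S^n$ if $q=-p$. We obtain a triangle
\[
\bk_{M\times M}\to K_\pi\to\bk_{\{q=-p\}}[-n]\xrightarrow{+1}.
\]
Hence there is a morphism $K_\pi\circ F\to(-\mathrm{id})_*F[-n]$ with constant cone. Apply this twice and use (T1).
\end{proof}

\section{Thom classes from simple loops}
\label{Sec:Thom}

In this section $\bk=\Z$, and $\{\Lambda_t\}_{0\le t\le T}$ is a simple loop at $\Lambda_N$. For $t$ near $0$ or $T$, the Legendrian $\Lambda_t$ is the lift of a hypersurface $N_t$ close to $N$, and $N_t$ moves transversally to $N$. After reversing time if necessary, we have for small $\varepsilon>0$
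\[
N_\varepsilon\subset B_2^\circ,\qquad N_{T-\varepsilon}\subset B_1^\circ .
\]

Put $B=B_2$. Let $\Loc(B)\subset D^b(\Z_B)$ be the full subcategory of complexes with locally constant cohomology. We call such a complex \emph{perfect} if its stalks have finitely generated cohomology. Set
\[
F=\Z_{B_1},\qquad \cP=(F_T)^{(2)}\in\Loc(B).
\]
By Lemma \ref{lem:simple}, $\cP$ is perfect. The next lemma says that $\cP$ plays the role of the cohomology of the homotopy fibre of $N\to B$.

\begin{lemma}\label{lem:adjoint}
There is a morphism $\epsilon:\cP\to\Z_N$ on $B$ that induces a bijection
\[
\Hom(\cE,\cP)\longrightarrow\Hom(\cE,\Z_N)
\]
for every $\cE\in\Loc(B)$.
\end{lemma}

\begin{proof}
Let $G\in D_{\Lambda_N}$ be the extension by zero of $\cE|_{B^\circ}$. Since the loop is simple, (T2) gives $\Hom(G,F_\varepsilon)\cong\Hom(G,F_{T-\varepsilon})$. That is,
\[
\Hom_{B^\circ}(\cE,F_\varepsilon)\cong\Hom_{B^\circ}(\cE,F_{T-\varepsilon}),
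\]
naturally in $\cE$. By (T3), the restriction of $F_\varepsilon$ to $B^\circ$ is the constant sheaf on a collar $N\times(0,\varepsilon]$. So the left side is $\Hom_N(\cE|_N,\Z)=\Hom(\cE,\Z_N)$. Again by (T3), and because $N_{T-\varepsilon}\subset B_1^\circ$, the restriction of $F_{T-\varepsilon}$ to $B^\circ$ is isomorphic to $\cP$. So the right side is $\Hom(\cE,\cP)$. By naturality, the bijection is composition with the morphism $\epsilon$ that corresponds to $\mathrm{id}_\cP$.
\end{proof}

By the lemma, the restriction morphism $\Z_B\to\Z_N$ factors through $\epsilon$. Complete the factorization to a morphism of triangles
\[
\begin{array}{ccccccc}
\cD&\longrightarrow&\Z_B&\longrightarrow&\cP&\xrightarrow{+1}\\
\big\downarrow{\scriptstyle u}&&\big\|&&\big\downarrow{\scriptstyle\epsilon}\\
\Z_{B^\circ}&\longrightarrow&\Z_B&\longrightarrow&\Z_N&\xrightarrow{+1}
\end{array}
\]
The complex $\cD$ is perfect. By the five lemma, $u$ induces a bijection
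\begin{equation}\label{eq:u}
\Hom(\cE,\cD)\cong\Hom(\cE,\Z_{B^\circ})\qquad\text{for all }\cE\in\Loc(B).
\end{equation}
If $\cE$ is perfect, we can apply this to the shifts of its dual $\cE^\vee$. The result is a natural isomorphism
\begin{equation}\label{eq:rel}
\RG(B;\cE\otimes\cD)\cong \RG(B,N;\cE).
\end{equation}

\begin{proposition}\label{prop:invertible}
We have $\cD\cong\cL[-m-1]$ for some integer $m$ and some local system $\cL$ with fibre $\Z$. In particular there is a triangle
\begin{equation}\label{eq:P}
\Z_B\to\cP\to\cL[-m]\xrightarrow{+1}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\omega$ be the orientation sheaf of $B$ shifted by $\dim B$, and put $\cS=\omega\otimes\cD$. For perfect $\cE$, Poincar\'e--Verdier duality and \eqref{eq:rel} give natural isomorphisms
\[
\RG(B;\cE)^\vee\cong \RG(B,N;\cE^\vee\otimes\omega)\cong \RG(B;\cE^\vee\otimes\cS).
\]
The complex $\cE^\vee\otimes\cS$ is again perfect, so we may apply this twice:
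\[
\RG(B;\cE)\cong \RG(B;\cE\otimes\cS^\vee\otimes\cS).
\]
Thus $\Z_B$ and $\cS^\vee\otimes\cS$ represent the same functor on perfect complexes. By the Yoneda lemma they are isomorphic.

It follows that a stalk of $\cS$, tensored with any field, has cohomology of total dimension one. Since the stalk has finitely generated cohomology, it is a shift of $\Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:thom}]
Put $m_2=m$ and $\cL_2=\cL$. As $\cL^\vee\cong\cL$, the morphism $u$ is a class $U_2\in H^{m+1}(B,N;\cL)$. The isomorphism \eqref{eq:rel} is the cup product with this class, which proves \eqref{eq:thom}.

Let $\tilde B$ be the universal cover of $B$, and $\tilde N$ the preimage of $N$. Apply \eqref{eq:u} to the shifts of the local system $\Z[\pi_1B]$. We find that cup product with $U_2$ is an isomorphism $H^*(\tilde B;\Z)\to H^{*+m+1}(\tilde B,\tilde N;\Z)$. A complex of abelian groups with acyclic derived dual is acyclic. Hence cap product with $U_2$ is an isomorphism $H_{*+m+1}(\tilde B,\tilde N;\Z)\to H_*(\tilde B;\Z)$.

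Let $Y$ be the homotopy fibre of $\tilde N\to\tilde B$, which is also that of $N\to B$. The cap product is induced fibrewise by a map from the chains of $(\operatorname{cone}Y,Y)$ to $\Z$, placed in degree $m+1$. If this map were not a quasi-isomorphism, the lowest homology group of its mapping cone would survive in the Serre spectral sequence over the simply connected base $\tilde B$. So $Y$ has the homology of $S^m$; compare \cite[\S4]{Sp}.

The antipodal map of $S^*M$ takes a simple loop at $\Lambda_N$ to a simple loop at the opposite lift. This gives the same statements for $B_1$.
\end{proof}

\begin{remark}\label{rem:BS}
Suppose that $M$ is simply connected and $B_1$ is a ball. Then $H^*(B_2,N)=\tilde H^*(M)$, and \eqref{eq:thom} says that the ring $H^*(M;\Z)$ is generated by $U_2$. This is the conclusion of the Bott--Samelson theorem.
\end{remark}

\section{Topology of hypersurfaces with embedded Gauss images}
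\label{Sec:topology}

From now on $M=S^{n+1}$, and we assume the hypothesis of Theorem \ref{thm:main}. Let $m_j,\cL_j,U_j$ be given by Theorem \ref{thm:thom}. The groups $H^i(B_2,N;\Z_2)=H^i(S^{n+1},B_1;\Z_2)$ vanish for $i\le1$, so $m_2\ge1$. Likewise $m_1\ge1$.

\begin{proposition}\label{prop:degree}
We have $g(m_1+m_2)=2n$.
\end{proposition}

\begin{proof}
We use $\Z_2$-coefficients. Let $\Lambda$ be the Legendrian covering $L$, and let $\psi$ be the end of a contact isotopy with $\psi(\Lambda)=\Lambda_N$. Consider the simple loop $\psi\phi_t(\Lambda)$, $0\le t\le2\pi/g$, with the flow run in the direction of Lemma \ref{lem:sphere}. This is also the direction fixed in Section \ref{Sec:Thom}. Let $s$ be the integer that Lemma \ref{lem:simple} attaches to the loop.

Transport along the $g$-fold iterate of the loop is $K_{2\pi}\circ$, conjugated by the autoequivalence attached to $\psi$. Complexes with locally constant cohomology have zero microlocal stalks. Hence Lemma \ref{lem:sphere} and (T1) give $gs=2n$.

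It remains to show that $s=m_1+m_2$. Let $X$ be the transport of $(\Z_2)_{B_1}$ once around the loop. It is simple of degree $s$. By \eqref{eq:P}, the top cohomology sheaf of $X^{(2)}=\cP\otimes\Z_2$ is $\Z_2$, in degree $m_2$. So the top cohomology of $\RG(B_2,N;X^{(2)})$ is in degree $n+1+m_2$. By (T1), $H^i(M;X)=H^i(B_1;\Z_2)$, which vanishes for $i\ge n$. Now \eqref{eq:tri1} shows that
\begin{equation}\label{eq:top}
\text{the top cohomology of }\RG(B_1;X^{(1)})\text{ is in degree }n+m_2 .
\end{equation}

By \eqref{eq:thom}, the cohomology of $B_1$ with finite local coefficients vanishes above degree $n-m_1$, and $H^{n-m_1}(B_1;\Z_2)=\Z_2$. So \eqref{eq:top} forces $X^{(1)}$ to have a nonzero cohomology sheaf in some degree at least $m_1+m_2>m_2$. By \eqref{eq:tri2}, such a sheaf can only occur in degree $s$, and it has rank one. The top cohomology of $\RG(B_1;X^{(1)})$ is therefore in degree $n-m_1+s$. Comparison with \eqref{eq:top} gives $s=m_1+m_2$.
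\end{proof}

We next compute the cohomology of $N$. Take coefficients in $\Z$ or in a field, and suppose that $(B_1,N)$ and $(B_2,N)$ have untwisted Thom classes of degrees $p+1$ and $q+1$, with $p,q\ge1$. Put $A=H^*(N)$ and $A_j=H^*(B_j)$. By the Mayer--Vietoris sequence and Alexander duality, the $A_j$ are subrings of $A$, and
\begin{equation}\label{eq:MV}
A^i=A_1^i\oplus A_2^i\quad(0<i<n),\qquad A_1^i=A_2^i=0\quad(i\ge n).
\end{equation}
The coboundary map followed by the inverse Thom isomorphism gives surjections
\[
\delta_1:A^i\to A_1^{i-p},\qquad\delta_2:A^i\to A_2^{i-q}.
\]
The map $\delta_j$ has kernel $A_j$ and is right $A_j$-linear. For $0<i<n$ it maps the other summand of $A^i$ isomorphically onto its target. By induction on the degree, $A_1$ has a basis $u_0=1,u_1,\dots,u_{h-1}$ and $A_2$ has a basis $v_0=1,v_1,\dots$ with
\begin{equation}\label{eq:basis}
\delta_1v_k=u_{k-1},\qquad\delta_2u_k=v_{k-1}.
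\end{equation}
The degrees of the $u_k$ are the terms less than $n$ in the sequence $0,\ q,\ p+q,\ p+2q,\dots$. For the $v_k$, exchange $p$ and $q$. We write $a=v_1$ and $b=u_1$ when these exist. Then $A=A_1\oplus aA_1=A_2\oplus bA_2$, and $\delta_1$, $\delta_2$ extract the coefficients of $a$, $b$.

\begin{lemma}\label{lem:poincare}
The Poincar\'e polynomial of $N$ is
\[
\frac{(1+t^p)(1+t^q)(1-t^n)}{1-t^{p+q}} .
\]
Both $A_1$ and $A_2$ have rank $h=2n/(p+q)$. If $h$ is odd, then $p=q$.
\end{lemma}

\begin{proof}
The Poincar\'e polynomials $P,P_1,P_2$ of $A,A_1,A_2$ satisfy
\[
P=(1+t^p)P_1=(1+t^q)P_2=P_1+P_2-1+t^n .
\]
Solving these equations gives $P_1=(1+t^q)(1-t^n)/(1-t^{p+q})$. This yields $P$, and $P_1(1)=P_2(1)=2n/(p+q)$. Suppose that $h$ is odd, and let $\zeta$ be a primitive $(p+q)$-th root of unity. Then $\zeta^n=-1$. Since $P_1$ is a polynomial, $\zeta^q=-1$, and so $p=q$.
\end{proof}

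Over $\Z_2$ we can take $(p,q)=(m_1,m_2)$, and then $h=g$ by Proposition \ref{prop:degree}. This proves \eqref{eq:betti}, and shows that $m_1=m_2$ when $g$ is odd.

\begin{corollary}
A closed surface embedded in $S^3$ whose Gauss image is embedded is a sphere or an unknotted torus.
\end{corollary}

\begin{proof}
We have $g\le2$, so by \eqref{eq:betti} the surface is a sphere or a torus. The homotopy fibre of $N\to B_j$ is connected, so $\pi_1N\to\pi_1B_j$ is onto. In the case of a torus, both sides therefore have abelian fundamental group, and the torus is unknotted.
\end{proof}

\section{Restrictions on the degree and the multiplicities}
\label{Sec:restrictions}

We keep the notation of Section \ref{Sec:topology}.

\begin{lemma}\label{lem:derivation}
Take rational coefficients. Suppose that $h\ge3$ and $b^2=0$. Then $p+q$ is odd and $h=4$. The condition $b^2=0$ holds whenever $q$ is odd or $p\ne q$.
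\end{lemma}

\begin{proof}
If $q$ is odd, then $b^2=0$ by graded commutativity. If $p\neq q$, then $A_1$ is zero in degree $2q$. This proves the last assertion.

Write $x=x'+b\,\delta_2x$ with $x'\in A_2$. Since $b^2=0$, we have
\[
\delta_2(xy)\equiv\delta_2x\cdot y+(-1)^{q|x|}x\cdot\delta_2y\pmod{bA}.
\]
Put $D=\delta_1\delta_2$. Since $\delta_1$ is $A_1$-linear and $b\in A_1$, we get for $x,y\in A_1$
\[
D(xy)\equiv Dx\cdot y+(-1)^{(p+q)|x|}x\cdot Dy\pmod{bA_1}.
\]
Also $Db=0$. So $D$ induces a graded derivation of degree $-(p+q)$ of the nonzero finite-dimensional algebra $A_1/bA_1$.

An even derivation of this algebra cannot send an even element $y$ of positive degree to $1$. For it would send $y^k$ to $ky^{k-1}$, and $y$ is nilpotent. By \eqref{eq:basis} we have $Du_2=1$, so $p+q$ is odd. Then $h$ is even, by Lemma \ref{lem:poincare}. If $h>4$, the even derivation $D^2$ sends $u_4$ to $1$, which is impossible.
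\end{proof}

\begin{lemma}\label{lem:twisted}
If $\cL_1$ is nontrivial, then $m_2=1$, and $U_1^2$ is an untwisted rational Thom class for $(B_1,N)$, of degree $2m_1+2$. The same holds with the indices exchanged.
\end{lemma}

\begin{proof}
First take $\Z_2$-coefficients. The class $w=w_1(\cL_1)$ is a nonzero element of $A_1^1$. Hence $m_2=1$ and $w=b$. The Bockstein operator of $\cL_1|_N$ is $d=\Sq^1+\,w\,\cup$. For $x\in A_2$ we have $\delta_2(dx)=x$. So the rank of $d$ is at least $\dim A_2=\frac12\dim A$, and the complex $(A,d)$ is acyclic. Consequently $H^*(N;\cL_1\otimes\Q)=0$.

It follows that $H^*(B_1,N;\cL_1\otimes\Q)\to H^*(B_1;\cL_1\otimes\Q)$ is bijective. Multiplication by $U_1^2$ is the composition of this map with two isomorphisms \eqref{eq:thom}.
\end{proof}

\begin{proposition}\label{prop:g}
We have $g\in\{1,2,3,4,6\}$. If $g=6$, then $m_1=m_2$ is $1$ or even. If $g=4$, then $m_1+m_2$ is odd, or $\min(m_1,m_2)=1$, or $m_1=m_2$ is even.
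\end{proposition}

\begin{proof}
We use rational coefficients, and distinguish four cases.

Suppose that both $\cL_j$ are nontrivial. By Lemma \ref{lem:twisted}, $m_1=m_2=1$ and we can take $(p,q)=(3,3)$. Lemma \ref{lem:derivation} gives $h\le2$. So $n\in\{3,6\}$ and $g=n$.

Suppose that exactly one is nontrivial, say $\cL_1$. Then $m_2=1$ and we can take $(p,q)=(2m_1+1,1)$. Lemmas \ref{lem:poincare} and \ref{lem:derivation} give $h=2$. So $n=2(m_1+m_2)$ and $g=4$.

Suppose that both are trivial, and that $m_1\ne m_2$ or $m_2$ is odd. We take $(p,q)=(m_1,m_2)$, so that $h=g$. By Lemma \ref{lem:derivation}, either $g\le2$, or $g=4$ and $m_1+m_2$ is odd.

Finally, suppose that both are trivial and $m_1=m_2$ is even. Then $H^*(N;\Q)$ is concentrated in even degrees, and every Betti number is at most $2$. The group $\Z_g$ acts freely on $N$. By the Lefschetz fixed point theorem, every element other than the identity has trace zero on $H^*(N;\Q)$. So this representation is a multiple of the regular representation. Some $H^i(N;\Q)$ therefore contains the irreducible rational representation $\Q(e^{2\pi\sqrt{-1}/g})$. This field must have degree at most $2$ over $\Q$, which means that $g\in\{1,2,3,4,6\}$.
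\end{proof}

\begin{proposition}\label{prop:mult}
Suppose that $m_1=m_2=m$. If $g=3$, then $m\in\{1,2,4,8\}$. If $g\in\{4,6\}$ and $m$ is even, then $m=2$.
\end{proposition}

\begin{proof}
Let $g=3$. The $\Z_2$-cohomology of $B_1$ has rank one in degrees $0,m,2m$ and is zero otherwise. By \eqref{eq:thom} and Lefschetz duality, it satisfies Poincar\'e duality. So $\Sq^mb=b^2\ne0$, and Adams' theorem \cite{Ad} gives $m\in\{1,2,4,8\}$.

Now let $g\in\{4,6\}$ and let $m$ be even. By Lemma \ref{lem:twisted} both $\cL_j$ are trivial, so we can use integer coefficients. Define integers $c_k,d_k$ by
\[
av_{k-1}=c_kv_k,\qquad bu_{k-1}=d_ku_k\qquad(1\le k<g).
\]
By \eqref{eq:MV} these products vanish for $k=g$, and we put $c_g=d_g=0$. Set $\tau=c_2d_2$. By Lemma \ref{lem:derivation} and its symmetric version, $\tau\ne0$.

We have $\delta_1(a^2)=c_2b$. Writing $x=x'+a\,\delta_1x$ with $x'\in A_1$, we get
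\begin{align}
\delta_1(ax)&=x+(c_2b-a)\,\delta_1x,\label{eq:leib1}\\
\delta_1(x^2)&=2x\,\delta_1x+(c_2b-2a)(\delta_1x)^2.\label{eq:leib2}
\end{align}
Put $x=v_{k-1}$ in \eqref{eq:leib1} and apply $\delta_2$. This gives $c_k=c_2d_{k-1}-c_{k-2}$ for $3\le k\le g$, and there is a symmetric formula for $d_k$. Hence, in the range $k\le g$,
\[
c_3=\tau-1,\quad c_4=c_2(\tau-2),\quad c_5=\tau^2-3\tau+1,\quad c_6=c_2(\tau-1)(\tau-3),
\]
and similarly for $d_k$. So $\tau=2$ if $g=4$, and $\tau\in\{1,3\}$ if $g=6$.

Suppose that $g=6$ and $\tau=1$. Then $u_2=\pm b^2$ and $b^3=0$, so $u_2^2=0$. By \eqref{eq:leib2},
\[
\delta_2\delta_1(v_3^2)=2\,\delta_2(v_3u_2)=2\,av_3=2c_4v_4\ne0 .
\]
But $v_3^2\in A_2^n=0$, a contradiction.

Thus $\tau=2$ for $g=4$, and $\tau=3$ for $g=6$. By symmetry we may assume that $d_2=\pm1$. Then $\Sq^mb=b^2\ne0$ modulo $2$, and $B_1$ has no cohomology strictly between degrees $m$ and $2m$. So $m$ is a power of $2$.

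From here on we work modulo $3$, and $P^i$ denotes the Steenrod reduced power. We have $P^{m/2}b=b^3\ne0$. The reduced powers are generated by the $P^{3^i}$, so $P^{3^i}b\ne0$ for some $3^i\le m/2$. The degree $4\cdot3^i$ of this operation must be $m$ or $2m$. Hence either $m=2$, or $m=4$ and $P^1b=\lambda b^2$ with $\lambda\neq0$.

Assume that $m=4$. By \eqref{eq:MV}, the map $P^1:A^{n-4}\to A^n$ is zero.

If $g=6$, then $a^2=0$ and $b^5=\pm2u_5\ne0$. Write $P^1a=\kappa v_2$. Then $0=P^1(a^2)=2\kappa c_3v_3$, so $\kappa=0$. Therefore $P^1(ab^4)=4\lambda\,ab^5\ne0$, a contradiction.

If $g=4$, then $a^3$ and $b^3$ are nonzero, and we can write $P^1a=\kappa a^2$. Applying $\delta_1$ and $\delta_2$ shows that $a^2b^2=c_2\,ab^3=d_2\,a^3b\neq0$. The equations $P^1(ab^2)=P^1(a^2b)=0$ become
\[
\kappa c_2+2\lambda=0,\qquad 2\kappa+\lambda d_2=0 .
\]
They give $\lambda=\tau\lambda=2\lambda$, again a contradiction.
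\end{proof}

Propositions \ref{prop:degree}, \ref{prop:g} and \ref{prop:mult}, together with Lemma \ref{lem:poincare}, prove Theorem \ref{thm:main}.

\section{Open problems and a conjecture}
\label{Sec:open}

The arguments above leave the following questions unanswered.

\begin{enumerate}
\item Theorem \ref{thm:thom} shows that the homotopy fibres of $N\to B_j$ are homology spheres. Are they homotopy spheres? When are the domains $B_j$ disc bundles?

\item Is every closed embedded hypersurface with embedded Gauss image diffeomorphic to an isoparametric hypersurface?

\item Some hypothesis relating $L$ to a hypersurface is used throughout. Does the restriction on $g$ hold for every embedded Lagrangian submanifold of $Q_n(\C)$ with finite first homology, where $g$ is the degree of a connected Legendrian lift?
\end{enumerate}

\smallskip\noindent
For $g=4$, Stolz \cite{St} proved that the multiplicities of a compact proper Dupin hypersurface are those of an isoparametric one. We expect that this too depends only on the Gauss image being embedded.

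\begin{conjecture}
In Theorem \ref{thm:main}, the triple $(g,m_1,m_2)$ is that of an isoparametric hypersurface also when $g=4$.
\end{conjecture}

\end{document}
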